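\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\paragraph{\it Proof.}}{$\square$\vskip0.4cm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Makeev's conjecture on universal covers and boxes inscribed in
symmetric bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
First, we disprove Makeev's conjecture in every dimension $n\ge4$. Thus the
$n$-dimensional analogue of the rhombic dodecahedron covers all sets of
diameter $1$ if and only if $n\le3$. The proof is a Whitney trick, carried
out on the support function, which removes circumscribed polytopes two at a
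time. In $\R^4$ we also give an explicit counterexample.

Second, we show that a box has a similar copy inscribed in every centrally
symmetric convex body in $\R^3$ if and only if it has a square face. This
answers a question of Hausel, Makai and Sz\H ucs, and refutes the solution
of Knaster's problem for rectangles claimed by Griffiths.

\vskip.4cm\noindent
{\bf Keywords and phrases:} universal covers, constant width, inscribed
boxes, Knaster's problem, general position, Whitney trick

\vskip.4cm\noindent
{\bf 2020 Mathematics Subject Classification.} Primary: 52A20; Secondary:
52A15, 55M20
\end{abstract}

\section{Introduction}

Many theorems on inscribed and circumscribed polytopes are proved by showing
that the number of solutions is generically odd. When that number is even,
the geometric question is usually left undecided. Both themes of the paper
\cite{HMS} of Hausel, Makai and Sz\H ucs lead to questions of this kind, and
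we decide both.

The first theme is that of {\em universal covers}: sets in $\R^n$ that
contain a congruent copy of every set of diameter at most $1$. Let $\Sigma$
be a regular simplex with unit edges, centre $0$ and vertices
$v_1,\dots,v_{n+1}$. Put
$$R=\{v_i-v_j\mid i\ne j\},\qquad
U_n=\{x\in\R^n\mid\la x,e\ra\le1/2\mbox{ for all }e\in R\}.$$
Makeev \cite{Mak1} conjectured that $U_n$ is always a universal cover. For
the hexagon $U_2$ this is P\'al's theorem \cite{Pal}. For the rhombic
dodecahedron $U_3$ it was proved independently in \cite{Mak2}, \cite{HMS}
and \cite{Kup}. For $n\ge4$ Kuperberg \cite{Kup} showed that the relevant
Euler class vanishes, and noted that this does not disprove the conjecture.
Recently Chen \cite{Chen} found other universal covers with $n(n+1)$ facets,
and excluded some other polytopes, among them the regular dodecahedron. As
far as we know, Makeev's conjecture has remained open for every $n\ge4$.

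Call a rotated copy $AR$ of $R$ a {\em frame}, and its elements {\em roots}.
A frame is a {\em solution} of an odd function $F:S^{n-1}\to\R$ if $F$ is
linear on it, i.e., agrees on it with a linear function. Our main result is

\begin{theorem}\label{main}
For every $n\ge4$ there is an odd polynomial on $S^{n-1}$ without solutions.
There are bodies of constant width $1$ in $\R^n$, arbitrarily close to a
ball, that lie in no congruent copy of $U_n$. Hence $U_n$ is a universal
cover if and only if $n\le3$.
\end{theorem}

We deduce it from the following proposition. A smooth odd function is called
{\em regular} if all its solutions are nondegenerate, in the sense made
precise in Section~\ref{covers}.

\begin{proposition}\label{cancel}
Let $n\ge4$ and $k\ge2$. If some regular function on $S^{n-1}$ has exactly
$k$ solutions, then another one has exactly $k-2$.
\end{proposition}

For arbitrary sections of a vector bundle such cancellation is classical,
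and the idea goes back to Whitney. For its use in converting a vanishing
obstruction into a geometric counterexample, compare Mabillard and Wagner
\cite{MW} on Tverberg type problems. Our difficulty is that we may only
change $F$, and this affects all frames with a root in the changed region.
We show that for $n\ge4$ changes near suitable curves create no unwanted
solutions.

In dimension four there is a second proof, independent of the first.

\begin{theorem}\label{quintic}
For all sufficiently small $\eps\ne0$ the function
$${\rm Re}(z^2\bar w)+\eps|z|^2\,{\rm Im}(z^2\bar w)$$
on $S^3\subset\C^2$ has no solution. The degree $5$ is the least possible:
in any dimension, every odd polynomial of degree at most $3$ has a solution.
\end{theorem}

The second theme is that of inscribed boxes, i.e., rectangular
parallelepipeds with all vertices on the boundary of a body. The positive
results of \cite{HMS} on cubes and square based boxes turn out to be sharp.

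\begin{theorem}\label{boxes}
For a box $B$ inscribed in $S^2$ the following are equivalent.
\begin{enumerate}
\item[(i)] $B$ has a square face.
\item[(ii)] Every continuous even function on $S^2$ is constant on the
vertices of some rotated copy of $B$.
\item[(iii)] Every centrally symmetric convex body in $\R^3$ has an
inscribed box similar to $B$.
\end{enumerate}
\end{theorem}

The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are in
\cite[\S3.1]{HMS}. Our part, (iii)$\Rightarrow$(i), answers the Question in
\cite[\S5]{HMS} negatively, even for smooth convex surfaces. It contradicts
the theorem of \cite[\S4]{HMS}, which asserts (iii) for all boxes. That
theorem was derived from Theorem D of Griffiths \cite{Gr}, according to which
a continuous function on $S^2$ is constant on the vertices of some rotated
copy of any given inscribed rectangle. Errors in the intersection numbers of
\cite{Gr} have been pointed out before, see \cite{Mat}. We show that the
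statement of Theorem D is false for every non-square rectangle not lying on a
great circle. On great circles it holds by Livesay's theorem \cite{Liv}.
Counterexamples for certain non-rectangular quadruples on a great circle
were given by Karasev \cite{Kar}.

Section~\ref{covers} reduces Theorem~\ref{main} to Proposition~\ref{cancel},
which is proved in Section~\ref{whitney}. Sections~\ref{four} and~\ref{box}
contain the proofs of Theorems~\ref{quintic} and~\ref{boxes}.

\section{Universal covers: proof of Theorem~\ref{main}}\label{covers}

In this section and the next, $n\ge4$ and $N=\binom n2=\dim SO(n)$. Functions
on $S^{n-1}$ are smooth and odd, except for cut-off functions, which are
smooth and even.

The set $R$ consists of $N+n$ antipodal pairs. As representatives we take the
basis $b_k=v_k-v_{k+1}$ $(1\le k\le n)$ and the remaining vectors $v_i-v_j$
with $i<j$, which we list as $e_1,\dots,e_N$. Write $e_i=\sum_{k\in I_i}b_k$,
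and define $\delta=\delta^F:SO(n)\to\R^N$ by
$$\delta_i(A)=F(Ae_i)-\sum_{k\in I_i}F(Ab_k).$$
Then $AR$ is a solution if and only if $\delta(A)=0$. We call $F$
{\em regular} if $d\delta$ is invertible at every zero. After orienting
$SO(n)$, each zero then has a sign.

A frame determines $A$ up to right multiplication by the finite group $G$ of
rotations preserving $R$. Such a multiplication composes $\delta$ with an
invertible linear map, so nondegeneracy is a property of the frame. By a
{\em perturbation} we mean an arbitrarily $C^1$-small change. Perturbing a
regular function moves its zeros slightly, and preserves regularity, the
signs and the number of solutions.

Fix a finite dimensional space $\cal P$ of odd polynomials that can
interpolate arbitrary odd data on any $2(N+n)$ antipodal pairs. By the
parametric transversality theorem \cite[Ch.~3]{Hir}, almost every
$F\in\cal P$ is regular.

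The next fact is due to Kuperberg \cite{Kup}. We include a different proof.

\begin{lemma}\label{even}
A regular function has an even number of solutions.
\end{lemma}

\begin{proof}
Let $M=O(n)/S_{n+1}$ be the closed connected $N$-manifold of regular
simplices with unit edges and centre $0$. Each frame is the set of edge
vectors of exactly two simplices $\pm S\in M$. For $S$ with vertices $u_i$
put
\begin{equation}\label{mu}
\mu(S)=\sum_{i<j}F(u_i-u_j)\,u_i\wedge u_j\in\Lambda^2\R^n\cong\R^N.
\end{equation}
This is independent of the numbering, and $\mu(-S)=-\mu(S)$. The linear map
$F|_R\mapsto\mu(\Sigma)$ is onto. It annihilates linear functions, since
$\sum v_i=0$, and by counting dimensions it annihilates nothing else. Hence
$\mu(A\Sigma)=(\Lambda^2A)L\delta(A)$ with a fixed isomorphism $L$. So the
solutions correspond to the antipodal pairs of zeros of $\mu$, and these
zeros are nondegenerate.

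Odd maps $M\to\R^N$ are the sections of a rank $N$ bundle over $M/\pm1$.
Therefore the parity of the number of pairs of zeros is the same for all odd
maps having $0$ as a regular value. We compute it for a convenient one.

Let $r$ be a reflection in a hyperplane. A symmetry of a simplex has trace at
least $-1$, whereas $-r$ has trace $2-n\le-2$. Thus $rS\ne-S$ for all $S$.
Consequently there are finitely many smooth, odd, $r$-invariant functions
$\varphi_j:M\to\R$ without a common zero. For almost all $c_j\in\R^N$ the
map $\psi=\sum\varphi_jc_j$ has $0$ as a regular value. At a fixed point of
$r$ we have $d\psi\circ dr=d\psi$. There $dr$ is not the identity, as $r$
is a nontrivial isometry of $M$. So $d\psi$ is singular there, and the point
is not a zero. Hence the zeros of $\psi$ come in quadruples $\pm S,\pm rS$.
\end{proof}

\paragraph{\it Proof of Theorem~\ref{main}.}
By Lemma~\ref{even} and Proposition~\ref{cancel} some $F$ has no solution.
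As $SO(n)$ is compact, this property survives uniform approximation, so we
may take $F$ to be an odd polynomial. For small $\eps>0$ the function
$h=1/2+\eps F$ is the support function of a convex body $K$ of constant width
$1$. Suppose $K\subset AU_n+x$. We may assume $A\in SO(n)$, since $U_n$ has
a hyperplane of symmetry. Then $\eps F(Ae)\le\la x,Ae\ra$ for all $e\in R$.
Replacing $e$ by $-e$ gives equality, so $AR$ is a solution, a contradiction.
The case $n=1$ is trivial, and the cases $n=2,3$ are the results quoted in
the introduction. $\square$

\section{Cancelling solutions: proof of Proposition~\ref{cancel}}
\label{whitney}

\paragraph{The plan of the proof.}
We join two zeros of opposite signs by a generic arc $\gamma$ in $SO(n)$. Its
roots trace disjoint arcs on the sphere. Changing $F$ near these arcs, we
make $\gamma$ a nondegenerate curve of common zeros of
$\delta_1,\dots,\delta_{N-1}$, on which $\delta_N$ is positive just between
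the two zeros. Then we lower $F$ near the arc traced by $e_N$.
Section~\ref{position} controls the other frames during these changes, and
Section~\ref{derivatives} provides the derivatives needed along $\gamma$.

\subsection{General position}\label{position}

We use the following consequence of Sard's theorem.

\medskip\noindent
(GP) {\it Let $Z$ be a manifold, possibly with corners. Let
$\Phi:Z\times{\cal P}\to\R^m$ be smooth, and let each $\Phi(z,\cdot)$ be
affine, of rank greater than $\dim Z$. Then $\Phi(\cdot,P)$ has no zero for
almost every $P$.}
\medskip

Regard the pairs of roots of a frame as the edges of the complete graph on
$n+1$ vertices. A set of pairs spanning a subspace of dimension $d$ is a
graph with $n+1-d$ components, so it has at most $\binom{d+1}2$ members.
Since $n\ge4$,
\begin{equation}\label{slack}
N-\binom{n-d}2-\binom{d+1}2=d(n-1-d)\ge2\qquad(1\le d\le n-2).
\end{equation}
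Two frames are {\em neighbours} if their intersection is, in each of them,
the set of edge vectors of a facet of the simplex.

\begin{lemma}\label{frames}
Let two distinct frames have $m\ge1$ common pairs, spanning a subspace of
dimension $d$. Then $d\le n-1$, and either the frames are neighbours or
$m\le N-\binom{n-d}2-2$.
\end{lemma}

\begin{proof}
If two common roots have scalar product $-1/2$, their sum is a common root.
So in either frame the common pairs form $n+1-d$ disjoint complete graphs. In
particular $d=n$ would force the frames to coincide. For $d\le n-2$ use
(\ref{slack}). For $d=n-1$ the two complete graphs have $k\le l$ vertices,
where $k+l=n+1$, and $m=N-(k-1)(l-1)$. So either $m\le N-2$, or $m=N$ and
$k=1$ in both frames.
\end{proof}

The intersection of $AR$ and $BR$ is described by the relation
$\{(e,e')\in R^2\mid Qe=e'\}$, where $Q=A^{-1}B$. For distinct intersecting
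frames, we call the set of all $Q\in SO(n)$ with the same relation a
{\em pattern}. There are finitely many patterns. Each is an open subset of a
coset of a subgroup $SO(n-d)$, and so has dimension $\binom{n-d}2$.

\begin{lemma}\label{disjoint}
Every $F$ has a perturbation whose solutions are pairwise disjoint.
\end{lemma}

\begin{proof}
The pairs $(A,B)$ with $A^{-1}B$ in a given pattern form a manifold of
dimension $N+\binom{n-d}2$. Consider the map
$P\mapsto(\delta^P(A),\delta^P(B))$ on $\cal P$. Its first component has rank
$N$. A polynomial vanishing on $AR$ can take arbitrary values on the $N+n-m$
pairs of $BR\setminus AR$. The values making it linear on $BR$ form a space
of dimension $n-d$. Hence the rank is at least
$$2N+d-m\ge2N-\binom d2=N+\binom{n-d}2+d(n-d).$$
Now apply (GP) to $F+P$, for each pattern.
\end{proof}

Let $J=[-1,2]$. A smooth arc $\gamma:J\to SO(n)$ is {\em generic} if:
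\begin{enumerate}
\item[(G1)] the maps $t\mapsto\gamma(t)e$, $e\in R$, are embeddings with
pairwise disjoint images;
\item[(G2)] for any patterns $\Pi_1,\dots,\Pi_s$ with $s\le N+n$, the tuples
$(B,t_1,\dots,t_s)$ with distinct $t_j$ and $\gamma(t_j)^{-1}B\in\Pi_j$ form
a manifold (with corners) of dimension $N+s-\sum_j(N-\dim\Pi_j)$, which is
empty if this number is negative.
\end{enumerate}
Any smooth arc $\gamma_0$ is a $C^\infty$-limit of generic ones. Indeed,
consider $\gamma_0(t)\exp Y(t)$, where $Y$ is a small $\so(n)$-valued
polynomial of degree at most $N+n$. Its values at up to $N+n$ distinct times
depend submersively on $Y$, and so does its $1$-jet at one time. Parametric
transversality gives (G2) for almost all $Y$. It also gives (G1), since the
conditions $\gamma(t)e=\gamma(t')e'$ $(t\ne t')$ and $\gamma'(t)e=0$ have
codimension $n-1\ge3$.

For a generic arc put
$$\Gamma^+=\bigcup_{e\in R}\gamma(J)e,\qquad
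\Gamma=\bigcup_{i=1}^N\pm\gamma(J)e_i.$$
We say that $F$ is {\em adapted} to $\gamma$ if the only frames $X$ that meet
$\Gamma^+$, and for which $F$ is linear on $X\setminus\Gamma$, are the frames
$\gamma(t)R$.

\begin{lemma}\label{adapt}
Every $F$ has an adapted perturbation with the same values and first
derivatives at all points of $\Gamma^+$.
\end{lemma}

\begin{proof}
Let $\chi\ge0$ be a smooth even function with zero set $\Gamma^+$. Then
$d\chi=0$ on $\Gamma^+$. We show that $\tilde F=F+\chi P$ is adapted for
almost all $P\in\cal P$.

Let $X=BR$ meet $\Gamma^+$ and differ from all $\gamma(t)R$. By (G1) it meets
$\gamma(t)R$ for exactly $s$ times $t_1,\dots,t_s$, where $1\le s\le N+n$.
Let $\Pi_j$ be the corresponding patterns and $m_j$ the numbers of common
pairs. Then $(B,t_1,\dots,t_s)$ lies in the open part $Z$ of the manifold in
(G2) where all the other roots of $BR$ are outside $\Gamma^+$. At these other
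roots the values of $\tilde F$ can be varied freely. There are finitely many
manifolds $Z$, so it suffices to treat one.

\medskip\noindent{\it 1. Case: $X$ is not a neighbour of any $\gamma(t_j)R$.}
Lemma~\ref{frames} gives $\dim Z\le N-\sum m_j-s$. Linearity on the
$N+n-\sum m_j$ pairs outside $\Gamma^+$ imposes at least $N-\sum m_j$
independent conditions on $P$. So (GP) applies.

\medskip\noindent{\it 2. Case: $X$ is a neighbour of $\gamma(t_1)R$, say.}
Here $\dim\Pi_1=0$, and every pattern has codimension at least $n-1$. Thus
$\dim Z\le1-(s-1)(n-2)$, whence $s=1$ and $\dim Z=1$. The common facet
contains at least $n-2\ge2$ of the roots $\gamma(t_1)b_k$, and these are not
in $\Gamma$. Take two of them. In the simplex of $X$ each is an edge
$u_i-u_j$ of a facet, whose opposite vertex we call $u_0$. Linearity on
$X\setminus\Gamma$ requires
$$\tilde F(u_i-u_j)=\tilde F(u_i-u_0)-\tilde F(u_j-u_0).$$
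The roots on the right are outside $\Gamma^+$. So the two edges give two
independent conditions on $P$, and (GP) applies again.
\end{proof}

\begin{lemma}\label{thin}
Let $C=-C\subset S^{n-1}$ be compact. Let $\Omega$ be an open set of frames,
possibly empty, containing every frame $X$ that meets $C$ and for which $F$
is linear on $X\setminus C$. Then $C$ has an open neighbourhood $U$ with the
following property. If $\tilde F-F$ has compact support in $U$, then $F$ and
$\tilde F$ have the same solutions outside $\Omega$, and coincide near the
roots of these solutions.
\end{lemma}

\begin{proof}
It suffices to find $U=-U$ such that no frame $X\notin\Omega$ meeting $U$ has
$F$ linear on $X\setminus U$. If the $1/j$-neighbourhood of $C$ fails for
every $j$, take a limit $X\notin\Omega$ of a subsequence of the offending
frames. It meets $C$. Its roots outside $C$ are limits of roots outside these
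neighbourhoods, so the values of $F$ satisfy all linear relations among them.
This contradicts the hypothesis.
\end{proof}

\subsection{Prescribing derivatives}\label{derivatives}

We identify tangent vectors $AY$ at $A\in SO(n)$ with $Y\in\so(n)$. Suppose a
function $H$ vanishes near the points $Ab_k$ and has gradient $A\ell_i$ at
$Ae_i$, where $\ell_i\in e_i^\perp$. Then $d\delta^H_i(Y)=\la\ell_i,Ye_i\ra$.

\begin{lemma}\label{jets}
(a) Fix linear forms $\alpha_1,\dots,\alpha_N$ on $\so(n)$. For
$\ell\in\prod_{i\le N}e_i^\perp$ define $D(\ell):\so(n)\to\R^N$ by
$$D(\ell)_i(Y)=\alpha_i(Y)+\la\ell_i,Ye_i\ra.$$
Then the sets $\{\det D(\ell)>0\}$ and $\{\det D(\ell)<0\}$ are connected.

(b) For a dense set of $v\in\so(n)$ we have $ve\ne0$ for all $e\in R$, and
there are $\ell_i\in e_i^\perp$ $(i<N)$ such that the $N-1$ forms
$\la\ell_i,Ye_i\ra$ have common kernel $\R v$.
\end{lemma}

\begin{proof}
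Let ${\cal L}=\prod_{i<N}e_i^\perp$ and $l=\dim\cal L$. For $\ell'\in\cal L$
let $W(\ell')\ne0$ be the common kernel of the first $N-1$ components of $D$.
All sets below are semialgebraic, so dimensions can be counted fibrewise.

Call $Y\ne0$ {\em special} if it annihilates a root. As $Y$ has rank at least
$2$, the roots it annihilates span a subspace of dimension $d$ with
$1\le d\le n-2$. Given these roots, the line $\R Y$ depends on at most
$\binom{n-d}2-1$ parameters. By (\ref{slack}), $Ye_i\ne0$ for at least
$\binom{n-d}2+1$ indices $i<N$. For each such $i$, the equation
$D(\ell)_i(Y)=0$ is a nontrivial affine condition on $\ell_i$. Hence the
$\ell'$ for which $W(\ell')$ contains a special vector form a set
${\cal B}_1$ of dimension at most $l-2$.

The non-special lines form the complement of finitely many subspaces of
codimension $n-1$ in a projective space of dimension $N-1$. The pairs
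$(\R Y,\ell')$ with $Y$ non-special and $Y\in W(\ell')$ form an affine bundle
$Z$ over this complement. So $Z$ is a connected analytic manifold of
dimension $l$. Let $Z_2\subset Z$ be the analytic subset where
$\dim W(\ell')\ge2$, and let ${\cal B}_2$ be its image in $\cal L$. The fibres
of $Z_2\to{\cal B}_2$ have positive dimension, so
$\dim{\cal B}_2\le\dim Z_2-1$. Since the image of $Z$ contains
${\cal L}\setminus{\cal B}_1$, it follows that $Z_2\ne Z$. Hence
$\dim Z_2\le l-1$ and $\dim{\cal B}_2\le l-2$.

Taking all $\alpha_i=0$, the density of $Z\setminus Z_2$ in $Z$ gives (b).

For (a), the complement $\cal O$ of the closure of
${\cal B}_1\cup{\cal B}_2$ is open, dense and connected. For
$\ell'\in\cal O$ the kernel $W(\ell')$ is a line $\R Y$ with $Ye_N\ne0$.
Therefore $\det D(\ell',\ell_N)$ is a non-constant affine function of
$\ell_N$. So the part of $\{\det D>0\}$ over $\cal O$ is an open set whose
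fibres are half-spaces, and it is connected. It is also dense in
$\{\det D>0\}$. The same holds for the other sign.
\end{proof}

\begin{lemma}\label{germ}
Let $F$ be regular with pairwise disjoint solutions, and let $\delta^F(A)=0$.
Let $F^*$ equal $F$ on $AR$ and near the points $Ab_k$. Suppose $A$ is a
nondegenerate zero of $\delta^{F^*}$, of the same sign as for $\delta^F$.
Then $F$ can be changed in an arbitrarily small neighbourhood of the points
$\pm Ae_i$ so that it equals $F^*$ near $AR$, remains regular, and keeps its
zeros and their signs.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{jets}(a) with $\alpha=d\delta^F(A)$. We obtain a
$C^1$-continuous path $F_s$ from $F$ to $F^*$, all of whose members equal $F$
on $AR$ and near the $Ab_k$, such that all $D_s=d\delta^{F_s}(A)$ are
invertible. Choose $\eta>0$ with $\|D_sY\|\ge3\eta\|Y\|$ for all $s$ and $Y$.

Suppose $\tilde F$ satisfies the conclusion with $F_s$ in place of $F^*$. In
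the exponential chart at $A$ choose a ball $V$ about $A$ on which
$\|d\delta^{\tilde F}-D_s\|<\eta$. Let $\chi_r$ be a cut-off function equal
to $1$ near the points $\pm Ae_i$, supported within distance $r$ of them,
with gradient $O(1/r)$. Put $H=\chi_r(F_{s'}-F_s)$. Since $F_{s'}-F_s$
vanishes on $AR$,
$$\|H\|_{C^0}=O(r),\qquad\|H\|_{C^1}\le c\,\|F_{s'}-F_s\|_{C^1},$$
with $c$ independent of $r$. So $\|d\delta^H\|<\eta$ whenever $|s'-s|$ is
below a bound independent of $s$, $r$ and $\tilde F$. Then
$\delta^{\tilde F+H}$ is injective on $V$, and $A$ is its only zero there.

For small $r$ nothing changes in fixed small neighbourhoods of the zeros
outside $AG$, since the solutions are disjoint. Outside these neighbourhoods
and $VG$, the norm of $\delta^{\tilde F}$ has a positive lower bound, so for
small $r$ no zero is created. Thus $\tilde F+H$ satisfies the conclusion for
$F_{s'}$. Finitely many steps lead from $s=0$ to $s=1$.
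\end{proof}

\subsection{The cancellation}

\paragraph{\it Proof of Proposition~\ref{cancel}.}
Let $F$ be regular with $k\ge2$ solutions. By Lemma~\ref{disjoint} we may
assume that they are disjoint. We keep the letter $F$ for the successive
modifications.

\medskip\noindent{\it 1. The arc.}
The map $\delta:SO(n)\to\R^N$ has degree $0$, so it has zeros of both signs.
There are zeros $A_0,A_1$ of opposite signs with $A_0R\ne A_1R$. Indeed, if a
positive and a negative zero give the same frame, then any zero giving
another frame can be paired with one of them.

Write $A_1=A_0\exp v_0$, and choose $v$ close to $v_0$ as in
Lemma~\ref{jets}(b). Take a generic arc $\gamma$ close to
$t\mapsto A_0\exp tv$. Since $A_0R\cap A_1R=\emptyset$, adding small
multiples of bump functions at the points $\pm A_je_i$ moves our two zeros to
$\gamma(0)$ and $\gamma(1)$. The solutions remain disjoint.

Put $v(t)=\gamma(t)^{-1}\gamma'(t)$. Let $\ell_i(t)$ be the component
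orthogonal to $v(t)e_i$ of the vector $\ell_i$ from Lemma~\ref{jets}(b). As
$v(t)$ is close to $v$, the forms $\la\ell_i(t),Ye_i\ra$, $i<N$, are
independent for every $t\in J$.

\medskip\noindent{\it 2. A model along the arc.}
By (G1) we can prescribe values and normal derivatives independently on the
arcs $\gamma(J)e_i$. Choose $F^*$ equal to $F$ near $\Gamma^+\setminus\Gamma$
with
\begin{equation}\label{model}
\delta^{F^*}(\gamma(t))=(0,\dots,0,t(1-t))\qquad(t\in J).
\end{equation}
Choose $H$ vanishing on $\Gamma^+$, supported near the arcs
$\pm\gamma(J)e_i$ with $i<N$, and having gradient $\gamma(t)\ell_i(t)$ at
$\gamma(t)e_i$. Add a large positive multiple of $H$ to $F^*$. This preserves
(\ref{model}) and makes $d\delta^{F^*}_1,\dots,d\delta^{F^*}_{N-1}$
independent along $\gamma$, with common kernel $\R\gamma'(t)$.

Since $t(1-t)$ has derivatives $1$ and $-1$ at $0$ and $1$, the points
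$\gamma(0),\gamma(1)$ are nondegenerate zeros of $\delta^{F^*}$ of opposite
signs. Replacing $\ell_1$ by $-\ell_1$ reverses both signs. So we may assume
that they agree with the signs for $F$. The other zeros of $\delta^{F^*}$
play no role.

We say that $F$ {\em fits} at a point if $F-F^*$ and its first derivatives
vanish there. At present $F$ fits on $\Gamma^+\setminus\Gamma$, and Steps
3--5 preserve this.

\medskip\noindent{\it 3. The ends.}
Apply Lemma~\ref{germ} at $\gamma(0)$ and at $\gamma(1)$. Then, for some
$0<a<1/4$, $F$ fits on $\gamma(t)R$ whenever $|t|\le2a$ or $|t-1|\le2a$.

\medskip\noindent{\it 4. The arc of $e_N$.}
The plane curve $(\delta_1,\delta_2)(\gamma(t))$, $2a\le t\le1-2a$, has
measure zero, so arbitrarily small translates of it avoid the origin. We
realize such a translation by a perturbation of $F$ whose support meets
$\Gamma^+$ only in the arcs $\pm\gamma((a,1-a))e_i$, $i=1,2$. Then we make
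$F$ adapted by Lemma~\ref{adapt}.

Let $C=\pm\gamma([2a,1-2a])e_N$. Suppose a frame $X$ meets $C$ and $F$ is
linear on $X\setminus C$. By adaptedness and (G1), $X=\gamma(t)R$ with
$2a\le t\le1-2a$. But then $\delta_1=\delta_2=0$ at $\gamma(t)$, which we
have excluded. So Lemma~\ref{thin} applies with $\Omega=\emptyset$. Replace
$F$ by
\begin{equation}\label{paste}
F+\chi\cdot(F^*-F),
\end{equation}
where $\chi$ is a cut-off function supported in $U$ and equal to $1$ near
$C$. The new function is regular with $k$ solutions. It fits on $C$ and
wherever the old one did. In particular, $\delta_N(\gamma(t))=t(1-t)$ for
$-2a\le t\le1+2a$.

\medskip\noindent{\it 5. The other arcs.}
Make $F$ adapted again, and let $C=\bigcup_{i<N}\pm\gamma([a,1-a])e_i$. A
frame $X$ meeting $C$, with $F$ linear on $X\setminus C$, would be
$\gamma(t)R$ with $a\le t\le1-a$ and $\delta_N(\gamma(t))=0$. This is
impossible, so we may apply Lemma~\ref{thin} and (\ref{paste}) once more. Now
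$F$ is regular, has $k$ solutions, and fits on $\gamma(t)R$ for all
$-2a\le t\le1+2a$.

\medskip\noindent{\it 6. Removing the two solutions.}
Make $F$ adapted a last time, and let $C=\pm\gamma([0,1])e_N$. By Step 2 and
the implicit function theorem, $\gamma([0,1])$ has an open neighbourhood $V$
in which all common zeros of $\delta_1,\dots,\delta_{N-1}$ lie on
$\gamma([-a,1+a])$. By (G1) we can shrink $V$ so that the compact set
$$C'=\{Be\mid B\in\overline V,\ e\in R,\ e\ne\pm e_N\}$$
misses $C$. By adaptedness, Lemma~\ref{thin} applies with
$\Omega=\{BR\mid B\in V\}$. We take $U$ disjoint from $C'$.

Let $\psi$ be a smooth odd function with compact support in $U$, non-negative
on $\gamma(J)e_N$ and equal to $1$ on $\gamma([0,1])e_N$. Passing from $F$ to
$F-\psi$ does not change $\delta_1,\dots,\delta_{N-1}$ on $V$, while
$$\delta_N^{F-\psi}(\gamma(t))=t(1-t)-\psi(\gamma(t)e_N)<0
\qquad(-a\le t\le1+a).$$
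So $F-\psi$ has no solution in $\Omega$, where $F$ had exactly two. By
Lemma~\ref{thin} the solutions outside $\Omega$ are unchanged and remain
nondegenerate. This proves Proposition~\ref{cancel}, and with it
Theorem~\ref{main}. $\square$

\section{An example in $\R^4$: proof of Theorem~\ref{quintic}}\label{four}

The example is invariant under a circle of rotations. Test functions with a
circle of symmetries were used for other polytopes, by a different argument,
in \cite{Chen}.

\paragraph{\it Proof of Theorem~\ref{quintic}.}
By the discussion of (\ref{mu}), the simplex with vertices $u_i$ gives a
solution of $F$ if and only if
$$\theta_F(Y):=\sum_{i,j}F(u_i-u_j)\la Yu_i,u_j\ra=0
\quad\mbox{for all }Y\in\so(n).$$
On the sphere, an odd polynomial of degree at most $3$ equals a cubic form
$T(x)=T(x,x,x)$. From $\sum u_j=0$ and $\sum\la x,u_j\ra u_j=x/2$ we get
$\theta_T(Y)=-3\sum_iT(u_i,u_i,Yu_i)$. So the solutions of $T$ are the
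critical points of $\Phi=\sum_iT(u_i)$ on the compact manifold of simplices.
This proves the last assertion.

Now let $T={\rm Re}(z^2\bar w)$, $Q=|z|^2{\rm Im}(z^2\bar w)$ and
$X(z,w)=(iz,2iw)$. The flow of $X$ preserves $T$, so $\theta_T(X)=0$
identically. Hence $\theta_Q(X)=0$ at every solution of $T+\eps Q$ with
$\eps\ne0$. By compactness it suffices to show that $\theta_Q(X)\ne0$ at
every critical point of $\Phi$.

Regard $z,w$ as functions on the five vertices, and let $E$ denote the mean.
Rescale the simplex so that $1,z,\bar z,w,\bar w$ is an orthonormal basis of
the complex functions on the vertices. Then $|z|^2+|w|^2=2$. Put
$$c=Ez^2w,\quad d=Ez^2\bar w,\quad e=Ezw^2,\quad f=E\bar zw^2,\quad
h=Ew|w|^2.$$
We have $\Phi=5\,{\rm Re}\,d$. At a critical point, the infinitesimal
rotations $(iz,0)$, $(tw,-\bar tz)$ and $(t\bar w,-t\bar z)$, $t\in\C$, give
respectively $d\in\R$, $Ez|z|^2=0$ and $Ez^3=2f$. Using the flow of $X$ we
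may assume $h\ge0$. Expansion in our basis gives
$$\begin{array}{ll}
z^2=2f\bar z+dw+c\bar w,\qquad& z\bar z=2-w\bar w=1-hw-h\bar w,\\
zw=-hz+c\bar z+e\bar w,& z\bar w=-hz+d\bar z+\bar fw.
\end{array}$$
Compute $E|z|^4$, $E|zw|^2$, $Ez^2\bar zw$ and $Ez^2w\bar w$ from the
different factorizations into two quadratic monomials. This yields
\begin{equation}\label{rel}
\begin{array}{c}
|c|^2=5h^2-3|f|^2,\qquad |c|^2+|e|^2=d^2+|f|^2=1-3h^2,\\[2pt]
he=-3df,\qquad 2h(c+d)=e\bar f.
\end{array}
\end{equation}
In particular $2h^2(c+d)=-3d|f|^2$. If $h=0$, then $c=f=0$ and $d^2=1$. So
$c$ is real in all cases. Also $d\ne0$: if $h>0$ and $d=0$, then (\ref{rel})
gives in turn $c=e=0$, $f=0$ and $h=0$.

Let $(z',w')$ be a second vertex, and let $m$ be the mean, over all $25$
pairs, of
$$(z-z')^3(\bar z-\bar z')(\bar w-\bar w')
(\bar zz'-z\bar z'+2\bar ww'-2w\bar w').$$
The last factor is $2i\la X(z,w),(z',w')\ra$, so
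${\rm Re}\,m=-\frac2{25}\theta_Q(X)$. Define the skew form
$$[p,q]=E(p\bar z)E(qz)-E(pz)E(q\bar z)+2E(p\bar w)E(qw)-2E(pw)E(q\bar w),$$
and expand the first three factors. Terms with a constant argument vanish.
Terms with a linear argument sum to a multiple of
$(-3+1+2)Ez^3\bar z\bar w=0$. Thus
$$m/2=3[z\bar z\bar w,z^2]+3[z^2\bar w,z\bar z]+3[z^2\bar z,z\bar w]
+[z^3,\bar z\bar w].$$
The multiplication table and (\ref{rel}) give
\begin{align*}
[z\bar z\bar w,z^2]&=6d|f|^2+2c(h^2+cd)-2d(1-2h^2),\\
[z^2\bar w,z\bar z]&=6dh^2+2ch^2,\\
[z^2\bar z,z\bar w]&=d+dh^2-ch^2-6d|f|^2,\\
[z^3,\bar z\bar w]&=h^2(c+d)-2d(1-3h^2)-12d|f|^2.
\end{align*}
Eliminating $c^2$ and $ch^2$ we obtain
$$m=10d\,(12h^2-9|f|^2-1).$$

Suppose $m=0$. Then $h>0$; put $x=|f|^2/h^2$. By (\ref{rel}),
$$d^2=h^2(9-10x),\quad c^2=h^2(5-3x),\quad c=-d(1+3x/2),\quad|e|^2=9d^2x.$$
From $c^2\ge d^2>0$ we get $4/7\le x<9/10$. The equation
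$c^2+|e|^2=d^2+|f|^2$ becomes $90x^2-87x+4=0$. But this convex polynomial is
negative at both $4/7$ and $9/10$, a contradiction. $\square$

\section{Inscribed boxes: proof of Theorem~\ref{boxes}}\label{box}

We use the height $x_3$ and the longitude $\theta$ as coordinates on $S^2$.
Consider a non-square rectangle inscribed in $S^2$ and not lying on a great
circle. Up to rotation, its vertex set $Q$ has height $c$ and longitudes
$0,\beta,\pi,\pi+\beta$, where $0<c<1$ and $0<\beta<\pi/2$. The main step is

\begin{proposition}\label{band}
Let $0<\eta<\min(c,1-c)$. On the band $|x_3-c|\le\eta$, the function $x_3$ is
a uniform limit of continuous functions that are non-constant on every
rotated copy of $Q$ lying in the band.
\end{proposition}

First we reduce this to a problem on a cylinder. Let $g$ be a smooth function
with $g(\theta+\pi)=-g(\theta)$. Put $\kappa=c/(2-2c^2)$ and
$$s_\pm(\theta)=\pm\frac{g(\theta\pm\beta)-g(\theta)\cos\beta}{\sin\beta},
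\qquad p_\pm=\kappa(2g's_\pm-s_\pm^2-g^2).$$
Thus $s_\pm(\theta)$ is the derivative at $\theta$ of the linear combination
of $\cos$ and $\sin$ that agrees with $g$ at $\theta$ and $\theta\pm\beta$.
The functions $p_\pm$ have period $\pi$, and
\begin{equation}\label{Delta}
\Delta:=p_+-p_-=\kappa(s_+-s_-)(2g'-s_+-s_-).
\end{equation}
Let $\Psi(u,\theta)$ be a continuous function on $\R^2$, of period $2\pi$ in
$\theta$, with $\Psi(u,\theta)-u$ bounded. Let $E_\pm(\theta)$ be the set of
numbers $\lambda$ such that
$$\lambda=\Psi(u,\theta)=\Psi(2p_\pm(\theta)-u,\theta+\pi)
\quad\mbox{for some }u\in\R.$$
These sets depend only on $\theta$ modulo $\pi$.

\begin{lemma}\label{cylinder}
Suppose $E_+(\theta)\cap E_-(\theta+\beta)=\emptyset$ for all $\theta$. Then
for all small $\eps>0$ the function
$$F_\eps=c+\eps^2\,\Psi\Bigl(\frac{x_3-c-\eps g(\theta)}{\eps^2},\theta\Bigr)
=x_3+O(\eps)$$
is non-constant on every rotated copy of $Q$ in the band.
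\end{lemma}

\begin{proof}
Suppose this fails along a sequence $\eps\to0$. The heights of the four
vertices then differ by $O(\eps)$. So the rectangle is obtained from one at
height $c$, with longitudes $\theta,\theta+\beta,\theta+\pi,\theta+\pi+\beta$,
by a rotation through an angle $\tau=O(\eps)$ about a horizontal axis. The
vertex with initial longitude $\varphi$ gets height
$c\cos\tau+\sqrt{1-c^2}\cos(\varphi-\varphi_0)\sin\tau$, where $\varphi_0$
depends on the axis. Put
$\sigma(\varphi)=(\tau/\eps)\sqrt{1-c^2}\cos(\varphi-\varphi_0)$. The new
height and longitude are
$$c+\eps\sigma-\kappa\eps^2(\sigma^2+\sigma'^2)+O(\eps^3),\qquad
\varphi-2\kappa\eps\sigma'+O(\eps^2).$$
Hence at this vertex the first argument of $\Psi$ is
$$u=\frac{\sigma-g}\eps+\kappa(2g'\sigma'-\sigma'^2-\sigma^2)+O(\eps),$$
all functions being evaluated at $\varphi$.

The four values of $u$ have bounded differences, because $\Psi-u$ is bounded.
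Under $\varphi\mapsto\varphi+\pi$ the first term changes sign, while the
second is unchanged and bounded. Therefore $\sigma-g=O(\eps)$ at the four
longitudes, and the four values of $u$ are bounded.

Pass to a subsequence along which $\theta$, $\sigma$ and these values
converge. In the limit $\sigma=g$ at $\theta$ and $\theta+\beta$, so
$\sigma'(\theta)=s_+(\theta)$ and $\sigma'(\theta+\beta)=s_-(\theta+\beta)$.
The sums of the values of $u$ over the two diagonals are thus $2p_+(\theta)$
and $2p_-(\theta+\beta)$. The common limiting value of $\Psi$ lies in
$E_+(\theta)\cap E_-(\theta+\beta)$, a contradiction.
\end{proof}

\paragraph{\it Proof of Proposition~\ref{band}.}
We construct $g$ and $\Psi$ satisfying the hypothesis of
Lemma~\ref{cylinder}.

\medskip\noindent{\it 1. Case $\beta\ne\pi/3$.}
Let $j=5$ if $\beta=\pi/6$, and $j=3$ otherwise. Then
$\cos j\beta\ne\cos\beta$ and $\sin2j\beta\ne0$. Take $g=t\cos j\theta$, with
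$t>0$ so small that $|p_\pm|\le1$. By (\ref{Delta}),
$$\Delta=C\sin2j\theta,\qquad
C=\frac{2\kappa t^2(\cos\beta-\cos j\beta)(j\sin\beta-\sin j\beta)}
{\sin^2\beta}\ne0.$$
With $r=1+\frac12\sin2j\theta$ we have
$r\Delta=C(\frac14+\sin2j\theta-\frac14\cos4j\theta)$. Since
$e^{4ij\beta}\ne1$, there is a trigonometric polynomial $w$ with frequencies
$2j$ and $4j$ such that
$$w(\theta+\beta)-w(\theta)=r(\theta)\Delta(\theta)-C/4.$$
Let $\bar u$ be the point of $[-1,1]$ nearest to $u$, and put
$$\Psi=u+(r-1)\bar u-rp_-+w.$$
This is strictly increasing in $u$ and has period $\pi$ in $\theta$. So
$E_\pm(\theta)$ consists of the single number $\Psi(p_\pm(\theta),\theta)$.
Thus $E_-(\theta+\beta)=\{w(\theta+\beta)\}$, whereas
$E_+(\theta)=\{w(\theta+\beta)+C/4\}$.

\medskip\noindent{\it 2. Case $\beta=\pi/3$.}
Choose $g$ positive on $(0,\pi/3)$ and zero on $[\pi/3,\pi]$, with $g'>0$ on
$(0,\pi/6)$. Scale it so that $|p_\pm|\le0.01$. By (\ref{Delta}),
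$$\Delta=-\kappa\frac{g(\theta+\beta)^2}{\sin^2\beta}<0
\mbox{ on }(-\pi/3,0),\qquad
\Delta=-4\kappa gg'\cot\beta<0\mbox{ on }(0,\pi/6).$$
Also $p_\pm$ vanish at all multiples of $\pi/3$.

Let $I=[-\pi/4,\pi/8]$. On $[-2\pi/3,\pi/3]$ choose a continuous function $S$
that equals $|\Delta|/3$ on $I$, is positive outside $I$, and equals $2$
outside $I'=(-7\pi/24,\pi/6)$. Let $\bar u$ now be the point of $[-3,3]$
nearest to $u$. For $\theta\in[-2\pi/3,\pi/3]$ put
\begin{align*}
H(u,\theta)&=S(\theta)\bar u+2(u-\bar u)
 +\max(0,0.01-|\theta|)\,\bar u(\bar u^2-9),\\
\Psi(u,\theta)&=H(u,\theta)-u+p_+(\theta)+p_-(\theta)+\sin2\theta,\\
\Psi(u,\theta+\pi)&=u+\sin2\theta.
\end{align*}
At both ends of the interval the two formulas for $\Psi$ give
$u+\sin2\theta$. So they define a continuous function of period $2\pi$, and
$\Psi-u$ is bounded.

The equation in the definition of $E_\pm$ reads
$H(u,\theta)=\pm\Delta(\theta)$. As $H$ is odd in $u$, the elements of
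$E_\pm(\theta)$ are the numbers
$$\sin2\theta+2p_\pm(\theta)\pm y,\qquad\mbox{where }
H(y,\theta)=-\Delta(\theta).$$
For $|\theta|\ge0.01$ the function $H$ is strictly increasing in its first
argument. In this range $y=3$ on $I$, $y\ge0$ on $I'$, and $|y|\le0.01$
outside $I'$. For $|\theta|<0.01$ we have $-\Delta=3S$. Moreover $H>3S$ for
$y>3$, and $H<3S$ for $0<y<3$ and for $y<-3$. So in this range
$y\in\{3\}\cup[-3,0]$.

Up to an error of at most $0.04$, the difference of an element of
$E_+(\theta)$ and an element of $E_-(\theta+\beta)$ is
$$D=-\sqrt3\cos(2\theta+\pi/3)+y+y',$$
where $y$ belongs to $\theta$ and $y'$ to $\theta+\beta$. Angles are now
taken modulo $\pi$. There are three possibilities.

If one of $\theta,\theta+\beta$ is at distance less than $0.01$ from $0$,
then the other is outside $I'$, and the first term of $D$ is within $0.04$ of
$-\sqrt3/2$. So $D>2$ or $D<-0.8$.

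If this is not so, but one of $\theta,\theta+\beta$ lies in $I$, then
$D\ge2.99-\sqrt3$.

Otherwise $\pi/8<\theta<5\pi/12$, and $D\ge\sqrt3\sin(\pi/12)-0.02>0.4$.

In each case the difference is non-zero, as required. $\square$

\paragraph{\it Proof of Theorem~\ref{boxes}.}
We have to prove (iii)$\Rightarrow$(i). Let $B$ have vertices
$(\pm a_1,\pm a_2,\pm a_3)$ with distinct $a_k>0$. Its faces are non-square
rectangles at distances $a_1,a_2,a_3$ from the origin. Choose disjoint closed
bands about these three heights, and apply Proposition~\ref{band} in each to
the corresponding face. By extending the three functions we obtain continuous
even functions $F_m$ on $S^2$, converging uniformly to $|x_3|$, such that
$F_m$ is non-constant on the vertices of every copy of the $k$-th face in the
$k$-th band.

Suppose that each $F_m$ is constant on the vertices of some $A_mB$. A
subsequence of the $A_m$ converges to some $A$, and $|x_3|$ is constant on
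the vertices of $AB$. If $\nu$ is the third row of $A$, the numbers
$(a_1\nu_1\pm a_2\nu_2\pm a_3\nu_3)^2$ are all equal. Hence $\nu_i\nu_j=0$
for $i\ne j$. So, for some $k$, a copy of the $k$-th face in $AB$ is
horizontal at height $a_k$. For large $m$ in the subsequence, the vertices of
the corresponding face of $A_mB$ lie in the $k$-th band, a contradiction.

Thus some even function $F$ is non-constant on the vertices of every rotated
copy of $B$. By uniform approximation we may take it smooth. Put
$$q_1(x)=|x|^2F(x/|x|),\qquad q(x)=|x|^2+tq_1(x),\qquad K=\{q\le1\}.$$
The gradient of $q_1$ is odd and Lipschitz, say with constant $L$. So for
small $t>0$ the function $q$ is convex, and $K$ is a smooth centrally
symmetric convex body.

Suppose that the box $x+\lambda AB$, $\lambda>0$, is inscribed in $K$. For
each vertex $y$ of $\lambda AB$ we have $q(y+x)=q(y-x)$, since $q$ is even.
As $\nabla q_1$ is odd, this can be written as
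$$0=4\la x,y\ra+t\int_{-1}^1\la\nabla q_1(y+sx)-\nabla q_1(sx),x\ra\,ds.$$
Hence $|\la x,Av\ra|\le tL|x|/2$ for every vertex $v$ of $B$. These vertices
span $\R^3$, so $x=0$ if $t$ is small enough, depending only on $B$ and $L$.
But then $F$ is constant on the vertices of $AB$, a contradiction. $\square$

\paragraph{Remark.}
The function $x_3$ is constant only on the horizontal copies of $Q$, which
lie at heights $\pm c$. Modify it in the two bands about these heights by
Proposition~\ref{band}. The same limit argument gives a continuous function
that is non-constant on every rotated copy of $Q$. This is the counterexample
to Theorem D of \cite{Gr} announced in the introduction.

\paragraph{Question.}
Is every continuous function on $S^2$, not necessarily even, constant on the
vertices of some rotated copy of a given inscribed square? This is the table
problem on the sphere, see \cite{Mat}. Our method does not decide it, since
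$\Delta$ vanishes identically for $\beta=\pi/2$.

\end{document}
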